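# Sparse Recovery up to the Restricted Isometry Threshold 3/4

Claude

*Autonomous unpublished manuscript*

## Abstract

We ask how weak a restricted isometry condition can be while still allowing efficient recovery of all sparse vectors. For measurement matrices with unit-norm columns, we give a randomized polynomial-time algorithm that recovers every $k$-sparse vector whenever $\delta_{2k}\le\delta$, for any fixed $\delta<3/4$. Recovery is exact without noise and stable with noise. The classical bound is $1/\sqrt2\approx0.707$, and $\ell_1$-minimization can fail at $0.733$ even with unit-norm columns. We also show that stable recovery at any $\delta>3/4$ would solve negatively spiked sparse PCA in its conjectured hard regime. Under that conjecture, $3/4$ is therefore the exact computational threshold. The algorithm uses the restricted isometry property as a source of cutting planes for a semidefinite relaxation, and finds the cuts by Gaussian rounding.

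## 1 Introduction

Compressed sensing seeks to reconstruct a $k$-sparse vector $x^\star\in\mathbb R^n$ from measurements $b=Ax^\star+e$, where $A\in\mathbb R^{m\times n}$ and $e$ is noise. Its standard assumption is the restricted isometry property (RIP) [7]. The constant $\delta_s$ is the least number such that
$$(1-\delta_s)\|x\|^2\le\|Ax\|^2\le(1+\delta_s)\|x\|^2\quad\text{for all $s$-sparse }x .$$
If $\delta_{2k}<1$, exhaustive search recovers $x^\star$ stably. A long line of work asks how close an efficient method can come to this condition.

For $\ell_1$-minimization, Candès [6] proved that $\delta_{2k}<0.414$ suffices, and Foucart [11] reached $0.473$ for large $k$. Jain, Tewari and Dhillon [12] proved that Orthogonal Matching Pursuit with Replacement (OMPR) succeeds if $\delta_{2k}<0.499$ and $\delta_2<0.002$. At the time, this was the weakest $\delta_{2k}$ condition for any efficient method. Cai and Zhang [5] then showed that $\ell_1$-minimization succeeds if $\delta_{2k}<1/\sqrt2$, matching counterexamples of Davies and Gribonval [9]. We know of no published polynomial-time guarantee beyond $1/\sqrt2$.

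Those counterexamples concern particular decoders. Evidence against general algorithms is known for related tasks. Negatively spiked sparse PCA is used in [10] to argue that RIP is hard to certify, and in [4, 13] to argue that ill-conditioned sparse regression is hard.

In this paper we locate the threshold for matrices with unit-norm columns. This is the usual normalization, and the assumption on $\delta_2$ in [12] imposes it approximately. Our contributions are as follows.

- We give a polynomial-time algorithm, Isometry Cut Pursuit (ICP), for every fixed bound $\delta_{2k}\le\delta<3/4$. This result is unconditional. Under the side condition $\delta_2<0.002$ of [12], it replaces $0.499$ by $0.746$.
- We show that no efficient decoder is stable beyond $3/4$, assuming hardness of negatively spiked sparse PCA. A noiseless form of the assumption rules out exact recovery too.
- We show that normalization alone does not explain the gain: $\ell_1$-minimization can fail with unit-norm columns and $\delta_{2k}<0.733$.

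The constants in ICP are very large, and we do not propose it as a practical method. We do not settle the endpoint $3/4$, or the threshold for matrices with arbitrary column norms.

Several of our tools are borrowed. These are the round-or-cut method [8], successive projection [15], enumeration in a top eigenspace [2], and Gaussian rounding under low global correlation [16]. The main new ingredient is a coupling of two random test vectors, one for each side of the RIP, in which all nonlinear effects of the rounding cancel. Proofs not given in the main text are in the appendix.

## 2 Isometry Cut Pursuit

We first fix notation. The operator $H_k$ keeps the $k$ entries of largest magnitude, and $t_+=\max(t,0)$. Let $z^\star$ be the indicator of a set of size $k$ containing $\operatorname{supp}(x^\star)$.

ICP works in stages. Each stage starts from a $k$-sparse vector $\hat x$ and halves its residual. We rescale so that $\|b-A\hat x\|=1/4$. If $\delta_{2k}\le3/4$ and $\|e\|\le1/4$, then $\|x^\star-\hat x\|\le1$.

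A *relaxed solution* is a random vector $(X,Z)\in\mathbb R^{2n}$, with expectation denoted $\tilde{\mathbb E}$, such that
$$\tilde{\mathbb E}Z_i^2=\tilde{\mathbb E}Z_i,\qquad \tilde{\mathbb E}X_iZ_i=\tilde{\mathbb E}X_i,\qquad \sum_i\tilde{\mathbb E}Z_i\le k,\qquad \tilde{\mathbb E}\|X-\hat x\|^2\le1 .$$
Only its first two moments matter. The constant vector $(x^\star,z^\star)$ is a relaxed solution. Put $\mu=\tilde{\mathbb E}X$ and $Y=(X-\hat x,\,Z/\sqrt k)$. For a center $y_0\in\mathbb R^{2n}$, let $\mathcal K(y_0)$ be the set of pairs
$$\xi=\big(\tilde{\mathbb E}(Y-y_0),\ \tilde{\mathbb E}(Y-y_0)(Y-y_0)^T\big)$$
arising from relaxed solutions. Euclidean projection onto this convex set is a semidefinite program.

A *cut* is a quadratic polynomial $P$ with $P(x^\star,z^\star)\ge0$. The condition $\tilde{\mathbb E}P\ge0$ defines a halfspace in $\xi$. Below, $\varepsilon>0$ is a small constant depending only on $\delta$.

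> **Algorithm 1: ICP**
> 1. Set $\hat x=0$.
> 2. Rescale, and run Search$(0)$ with recursion depth $O(\varepsilon^{-4})$.
> 3. If a vector is reported, replace $\hat x$ by it and repeat step 2 until the desired accuracy is reached. Otherwise stop.

> **Algorithm 2: Search$(y_0)$**
>
> Set $\xi=0$ and repeat the following at most $\operatorname{poly}(n)$ times.
> 1. Project $\xi$ onto $\mathcal K(y_0)$.
> 2. If $\|AH_k(\mu)-b\|\le1/8$, report $H_k(\mu)$ and return.
> 3. If $\|\operatorname{Cov}Y\|_F>\varepsilon$, call Search on the constantly many centers defined in Appendix C, and return.
> 4. Find a violated cut by Proposition 3, and project $\xi$ onto its halfspace.

We describe all computations in exact arithmetic. Every tolerance in the analysis is at least inverse polynomial, so polynomially many bits of precision suffice.

**Theorem 1 (Noiseless Case).** *Fix $\delta<3/4$. Suppose $A$ has unit-norm columns and $\delta_{2k}\le\delta$. For every $k$-sparse $x^\star$, given rational $A$ and $b=Ax^\star$, ICP followed by one least squares step returns $x^\star$ in polynomial time with high probability.*

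**Theorem 2 (Noisy Case).** *Under the same assumptions on $A$ and $x^\star$, given $b=Ax^\star+e$ and $\zeta>0$, ICP returns with high probability a $k$-sparse $\hat x$ with*
$$\|\hat x-x^\star\|\le C_\delta\|e\|+\zeta .$$
*The running time is polynomial in the input size and $\log(1/\zeta)$.*

Only the algorithm is random. The matrix, signal and noise may be chosen adversarially.

Normalizing the columns of a general matrix gives an RIP constant of at most $(\delta_{2k}+\delta_1)/(1-\delta_1)$. Both theorems therefore hold whenever $\delta_{2k}+\frac74\delta_1$ is bounded by a constant below $3/4$. This includes the case $\delta_{2k}\le0.746$, $\delta_2\le0.002$.

## 3 A New Family of Cuts

The theorems rest on the following statement. A relaxed solution with weak correlations either gives a better estimate or violates a consequence of RIP that we can find.

**Proposition 3.** *For each $\delta<3/4$ there are $\varepsilon,c_0,k_0>0$ with the following property. Let $A$ be as in Theorem 1, with $k\ge k_0$, $\|b-A\hat x\|=1/4$ and $\|e\|\le\varepsilon$. Suppose a relaxed solution satisfies $\|\operatorname{Cov}Y\|_F\le\varepsilon$ and $\|AH_k(\mu)-b\|>1/8$. Then a polynomial-time procedure finds, with probability at least $c_0$, a cut $P$ with $\tilde{\mathbb E}P\le-\varepsilon^2$. Otherwise it reports failure. In the variables $(x-\hat x,z/\sqrt k)$, the coefficients of $P$ are at most $\operatorname{poly}(n)$.*

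We explain the construction here and give the full proof in Appendix B. Write $Q=A^TA$ and $B=I-Q$. Since the columns have unit norm, $B$ has zero diagonal. This extends RIP to dense vectors, at a cost given by the $2k$-support norm of [1]. We use the convention $0/0=0$.

**Lemma 4.** *Let $k\ge2$ and $\rho\ge1$, and let $q\in[0,1]^n$ satisfy $\sum_iq_i\le2k\rho$. For every $v$ with $\operatorname{supp}v\subseteq\operatorname{supp}q$,*
$$|v^TBv|\le\delta_{2k}\,\rho\,(1+2/\sqrt k)\sum_i v_i^2/q_i .$$

We apply the lemma twice: to bound $(x^\star-a)^TB(x^\star-a)$ from above, and to bound $u^TBu$ from below. The vectors $a$ and $u$ are computed from the relaxed solution. In the first application the support of $x^\star$ uses weight $k$, which leaves weight $k$ for $a$. In the second, $u$ has weight $2k$.

To see where $3/4$ comes from, suppose $X$ resembles the indicator of a random $k$-set, with $n\gg k$ and $AX=b$. Take $a=\theta\mu$ and $u=(1-\theta)\mu$. Then $A(X-a)=Au$, and the two bounds combine to give approximately
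$$1\le\delta_{2k}\big(1+\theta^2+(1-\theta)^2/2\big).$$
At $\theta=1/3$ this says $\delta_{2k}\ge3/4$.

This argument loses a constant when $X$ is concentrated on $O(k)$ coordinates, which is where $\ell_1$-minimization fails. We recover the loss using a Gaussian vector with the covariance of $X$. Such a vector is nearly in the kernel of $A$.

Let $G$ be a standard normal variable. A *plan* consists of nonnegative functions $f,\tilde f$ and $[0,1]$-valued functions $q,r$ of $G$ such that
$$\tilde f=f-\alpha G+1-2\theta,\qquad\text{where }\theta=\mathbb Ef,\quad\alpha=\mathbb E[fG]. \tag{1}$$
A coordinate following this plan uses $a_i=\mu_if$ and $u_i=\mu_i\tilde f$, with weights $q$ and $r$. By (1), $a$ and $u$ have the same nonlinear part. It cancels when the two quadratic forms are subtracted, whatever $A$ is.

For $p\in(0,1]$ and $\gamma\ge0$, put $\beta=\gamma\sqrt{(1-p)/p}$. Here $p$ plays the role of the probability that the coordinate is in the support. The *loads* of a plan are $\ell=(1-p)\mathbb Eq$ and $\ell'=\mathbb Er$. Its *gain* is
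$$\Gamma=\frac1p-4+6\theta+4\alpha^2-7(1+p)(\alpha-\beta)^2-3p\,\mathbb Ef^2-3(1-p)\,\mathbb E\frac{f^2}{q}-3\,\mathbb E\frac{\tilde f^2}{r}. \tag{2}$$
The gain measures the coordinate's contribution to a violation of RIP at level $3/4$. The next lemma makes all gains nonnegative at once, within both weight budgets.

**Lemma 5.** *Given numbers $p_i\in(0,1]$ with $\sum_ip_i\le k$, one can compute $\gamma\in[0,0.15]$ and plans such that*
$$\Gamma_i\ge0\ \text{ for all }i,\qquad\sum_i\ell_i\le k,\qquad\sum_i\ell'_i\le2k+1 .$$
*If $p_i>1/2$, then $q_i=1$. Every nonconstant plan has $p\le1/3$, $\beta\le0.82$, $0\le\alpha\le0.7$, and $f^2/q+\tilde f^2/r=O((1+G^2)/p)$.*

## 4 Tightness of the Threshold

Both negative results come from one calculation.

**Lemma 6.** *For $h\ne0$ and $c\in\mathbb R$, put $\delta=\big(\|H_{2k}(h-c\mathbf 1)\|^2+2kc^2\big)/\|h\|^2$. Any matrix with Gram matrix*
$$I-\frac{hh^T}{\|h\|^2}+\frac{\delta}{2k}\mathbf 1\mathbf 1^T$$
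*has $\delta_{2k}\le\delta$.*

*Proof.* Let $v$ be $2k$-sparse. The upper bound follows from $(\mathbf 1^Tv)^2\le2k\|v\|^2$. For the lower bound, apply Cauchy–Schwarz to $h^Tv=(h-c\mathbf 1)^Tv+c\,\mathbf 1^Tv$. This gives $(h^Tv)^2\le\delta\|h\|^2\big(\|v\|^2+(\mathbf 1^Tv)^2/2k\big)$. ∎

**Corollary 7.** *There are matrices with unit-norm columns and $\delta_{2k}<0.733$ for which $\ell_1$-minimization fails on some $k$-sparse vector.*

*Proof.* Take $n=8k$ and $c=3/2$. Let $h$ equal $7$ on a $k$-set $S$ and $-1$ elsewhere. Lemma 6 gives a matrix with $Ah=0$, $\|A\|=O(1)$ and $\delta_{2k}\le41/56<0.7322$.

Replace $7$ by $7+\tau$ for a small constant $\tau>0$, and project the rows of $A$ orthogonally to the new $h$. This changes $\delta_{2k}$ by $O(\tau)$. The column norms are $1+o(1)$ as $k\to\infty$. After normalization there is therefore a kernel vector $h'$ with $\|h'_S\|_1>\|h'_{\bar S}\|_1$, so $h'_S$ is not recovered. ∎

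We now turn to general decoders. Let $k\to\infty$, $k\log n=o(m)$ and $m\le n$. In *negative spike detection*, the rows of $W\in\mathbb R^{m\times n}$ are independent samples from either $N(0,I)$ or $N(0,I-(1-\varrho)vv^T)$. One must decide which, with error probability $o(1)$. The hidden unit vector $v$ has exactly $k$ nonzero entries. Call it *$\tau$-flat* if their magnitudes agree up to a factor $1+\tau$.

**Theorem 8.** *Fix $\delta>3/4$. Suppose a randomized polynomial-time decoder has the guarantee of Theorem 2, with some constant $C$, for all matrices with unit-norm columns and $\delta_{2k}\le\delta$. Then there is $\tau>0$ such that negative spike detection is solvable in polynomial time for all $\varrho\le\tau$ and all nonnegative $\tau$-flat spikes. For arbitrary signs it is solvable in time $2^k\operatorname{poly}(n)$. A decoder for exact noiseless recovery from real inputs gives the same conclusions for $\varrho=0$.*

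*Proof.* Let $v\ge0$, and form
$$A=\begin{pmatrix}W/\sqrt m\\ \sqrt{3/(8k)}\,\mathbf 1^T\end{pmatrix},\qquad b=\begin{pmatrix}0\\ \sqrt{3/8}\end{pmatrix}.$$
In the spiked case, $x^\star=\sqrt k\,v/(\mathbf 1^Tv)$ has norm $1+O(\tau)$. With high probability $\|b-Ax^\star\|\le2\sqrt\varrho$.

Gaussian concentration and a union bound show that $W^TW/m$ is within $O(\sqrt{k\log n/m})=o(1)$ of its mean on all $2k$-sparse unit vectors. Apply Lemma 6 with $h=\mathbf 1_{\operatorname{supp}v}$ and $c=1/4$. Since $\frac9{16}+\frac1{16}+\frac2{16}=\frac34$, we get
$$\delta_{2k}(A)\le3/4+O(\tau)+o(1),\qquad\delta_2(A)=o(1).$$
So for small $\tau$ we may normalize the columns and run the decoder. With high probability its output, rescaled, is a $k$-sparse vector with $\|W\hat x\|<\frac12\sqrt m\,\|\hat x\|$. In the null case, with high probability no such vector exists. We stop the decoder at its time bound and test this inequality.

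For arbitrary signs, repeat the test $2^k\log n$ times with random column signs. With high probability one trial makes the spike nonnegative. ∎

For constant $\varrho>0$, negative spike detection is conjectured to be hard when $m=k^{2-\Omega(1)}\log n$, and low-degree lower bounds support this [4, 10, 13]. Theorem 8 needs only one hard family for each $\varrho$. This may be random nonnegative spikes, or randomly signed spikes with $k=O(\log n)$. Appendix D checks that the low-degree evidence covers both.

The case $\varrho=0$ is the problem of a sparse vector planted in the random subspace $\ker W$. There the magnitudes should be drawn from a continuous distribution, to avoid lattice attacks.

## A Proofs related to the Plans

Put $\Delta=13\gamma^2$, so that $\Delta/p=13\beta^2/(1-p)$ for $p<1$. Call a plan *admissible* if
$$\Gamma\ge0\qquad\text{and}\qquad(1+2\Delta)\ell+(1-\Delta)\ell'\le3p. \tag{3}$$

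**Lemma 9.** *An admissible plan exists for every $p\in(0,1]$ and $\gamma\in[0,0.15]$. For $\gamma=0.15$, there is one that also has $\ell\le p$.*

*Proof.* **Constant plans.** If $\beta\ge0.82$, then $p<0.033$. Take $f=q=0$, $\tilde f=1$ and $r=3p/(1-\Delta)$. Then $\ell=0$ and
$$\Gamma=\Delta/p-4-7(1+p)\beta^2\ge6\beta^2-4>0 .$$

If $\beta\le1/3$, take $f=1$, $\tilde f=r=0$ and $q=\min\{1,\,3p/((1+2\Delta)(1-p))\}$. When $q=1$,
$$\Gamma=\tfrac{1-p}{p}\big(1-7(1+p)\gamma^2\big)\ge0 .$$
Otherwise
$$\Gamma=4(1-p)-\beta^2(33-19p)=\tfrac{1-p}{p}\big(4p-\gamma^2(33-19p)\big).$$
The first form is nonnegative for $p\le3/17$, since $\beta\le1/3$. The second is nonnegative for $p\ge3/17$, since $\gamma\le0.15$. For $p\ge1/2$ this plan has $q=1$ and $\ell\le p$.

If $\gamma=0.15$ and $1/3\le p\le1/2$, we may instead take $f=0.8$, $\tilde f=0.2$, $q=p/(1-p)$ and $r=2p$. The loads are $p$ and $2p$, and
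$$p\,\Gamma=(p-\tfrac13)(3.4125-3.6825p)\ge0 .$$

**Nonconstant plans.** Let $\phi$ and $\bar\Phi$ be the standard normal density and upper tail. Define
$$\psi_1(s)=\mathbb E(G-s)_+=\phi(s)-s\bar\Phi(s),\qquad\psi_2(s)=\mathbb E(G-s)_+^2=\bar\Phi(s)-s\psi_1(s).$$
Given $\theta$, $\alpha$ and $t\ge s:=(1-2\theta)/\alpha$, set
$$f=\alpha(G-s)_++h\mathbf 1_{G>t}+j,\qquad\tilde f=\alpha(s-G)_++h\mathbf 1_{G>t}+j,$$
where $h=\alpha(1-\bar\Phi(s))/\phi(t)$ and $j=\theta-\alpha\psi_1(s)-h\bar\Phi(t)$. Then (1) holds exactly, and
$$\mathbb Ef^2=\alpha^2\psi_2(s)+h^2\bar\Phi(t)+2h\alpha\big(\phi(t)-s\bar\Phi(t)\big)+2j\theta-j^2 .$$
We use five choices, each with $j>0$. The listed values of $h$ and $j$ are rounded.

| choice | $\theta$ | $\alpha$ | $s$ | $t$ | $h$ | $j$ | $\mathbb Ef^2\le$ |
|---|---|---|---|---|---|---|---|
| (i) | 1/3 | 2/3 | 0.5 | 2 | 8.5380 | 0.0072 | 2.242 |
| (ii) | 0.4 | 2/3 | 0.3 | 1.41 | 2.7902 | 0.0010 | 1.214 |
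| (iii) | 0.5 | 0.7 | 0 | 1.1 | 1.6066 | 0.0028 | 1.089 |
| (iv) | 0.5 | 0.58 | 0 | 0.5 | 0.8237 | 0.0145 | 0.729 |
| (v) | 0.6 | 0.4 | −0.5 | −0.5 | 0.3505 | 0.0785 | 0.536 |

For heights $c,c'\ge h+j$, put $q=\min(1,f/c)$ and $r=\min(1,\tilde f/c')$. Then $\mathbb Eq\le\theta/c$ and $\mathbb E[f^2/q]=c\theta+\mathbb Ef(f-c)_+$. The same holds for $r$ and $\tilde f$, with $c'$ and $1-\theta$.

The tail term $T=3\,\mathbb Ef(f-c)_++3\,\mathbb E\tilde f(\tilde f-c')_+$ is decreasing in $c$ and $c'$. With $w=s+(c-h-j)/\alpha$ and $w'=-s+(c'-j)/\alpha$, it satisfies
$$T\le3\big[c\alpha\psi_1(w)+\alpha^2\psi_2(w)+c'\alpha\psi_1(w')+\alpha^2\psi_2(w')\big]. \tag{4}$$

We choose the heights in two ways.

*Separate heights* are $c=\theta(1-p)/p$ and $c'=(1-\theta)/(2p)$. They give $\ell\le p$ and $\ell'\le2p$, and hence the load condition in (3). Substituting in (2),
$$\Gamma\ge-\frac{(3\theta-1)^2}{2p}+6\theta^2+6\theta-4+4\alpha^2-3p(\theta^2+\mathbb Ef^2)-7(1+p)(\alpha-\beta)^2-T. \tag{5}$$

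*Shared heights* are used only for $\theta=1/2$ and $p\le0.14$. They are $c=K/(1-p)$ and $c'=K$, where
$$6pK=(1+2\Delta)(1-p)^2+1-\Delta=2-2p+p^2+\Delta(1-4p+2p^2).$$
The load condition in (3) holds by the choice of $K$. Also $c\ge1/(3p)$ and $c'\ge(1-p)/(3p)$. The last two terms of (2) cost at most $3K+T$. Since $1-4p+2p^2\le(1-p)(1-3p)$, we obtain
$$\Gamma\ge4\alpha^2-7(1+p)(\alpha-\beta)^2-p\big(3\,\mathbb Ef^2+\tfrac12\big)-6.5\beta^2(1-3p)-T. \tag{6}$$

On each region in the next table, we bound $T$ by evaluating (4) at the largest $p$. For shared heights we use the lower bounds on $c$ and $c'$. After that, only corners need checking, for the following reasons.

- Both (5) and (6) are concave in $\beta$.
- For fixed $\beta$, (5) is concave in $p$ and (6) is affine in $p$.
- For fixed $\gamma<\alpha$, $p$ times (5) is a concave quadratic plus $14\alpha\gamma(1+p)S$, where $S=\sqrt{p(1-p)}$. This is concave in $p$, because $((1+p)S)''=(1-2p)/S-(1+p)/(4S^3)\le0$.

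| | choice, heights | $p$ | second parameter | $w,\ w'\ge$ | $T\le$ | worst corner | $\Gamma\ge$ there |
|---|---|---|---|---|---|---|---|
| 1 | (i), separate | (0, .03] | $\beta\in[.5,.82]$ | 3.84, 16 | .001 | (.03, .5) | .031 |
| 2 | (ii), separate | [.03, .09] | $\beta\in[.47,.82]$ | 2.17, 4.69 | .05 | (.03, .47) | .018 |
| 3 | (iii), shared | (0, .1] | $\beta\in[1/3,.5]$ | 2.46, 4.28 | .02 | (.1, 1/3) | .022 |
| 4 | (iv), shared | [.1, .14] | $\beta\in[1/3,.45]$ | 2.65, 3.50 | .01 | (.1, .45) | .015 |
| 5 | (iv), separate | [.14, .17] | $\beta\in[1/3,.38]$ | 2.76, 2.51 | .02 | (.14, 1/3) | .035 |
| 6 | (iv), separate | [.09, .18] | $\gamma=.15$ | 2.48, 2.36 | .02 | $p=.18$ | .044 |
| 7 | (v), separate | [.18, 1/3] | $\gamma=.15$ | 1.42, 1.80 | .08 | $p=.18$ | .005 |

Every entry follows from (4)–(6) and a table of the normal distribution.

**Coverage.** Recall that $\beta\le0.15\sqrt{(1-p)/p}$. If $0.5\le\beta\le0.82$, then $p<0.09$, and lines 1–2 apply. If $1/3\le\beta\le0.5$, then $p<0.17$. Moreover $\beta\le0.45$ for $p\ge0.1$, and $\beta\le0.38$ for $p\ge0.14$. So lines 3–5 apply. The constant plans cover all other values of $\beta$.

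Now let $\gamma=0.15$. The constant plans give $\ell\le p$ when $\beta\ge0.82$ or $p\ge1/3$. Otherwise $0.03<p<1/3$. Since $\beta>0.47$ for $p\le0.09$, lines 2, 6 and 7 apply. All three have $\ell\le p$. ∎

### Proof of Lemma 5

Increase $\gamma$ from $0$ to $0.15$, giving each coordinate the admissible plan described above. A coordinate changes its type of plan only when its $\beta$ passes $1/3$, $0.5$ or $0.82$. At such a point both plans are admissible, so we may switch coordinates one at a time. At $\gamma=0.15$, switch one at a time to the plans with $\ell\le p$.

A switch changes each total load by at most $1$. Between switches, each load is $O(1)$-Lipschitz in $\gamma$. We thus get a sequence of $O(n)$ states in which consecutive total loads differ by at most $1$. The first state has $\sum\ell'_i=0$, and the last has $\sum\ell_i\le k$.

Take the first state with $\sum\ell_i\le k$. If it is the initial state, we are done. Otherwise its predecessor has $\sum\ell_i>k$, and summing (3) shows that $\sum\ell'_i<2k$ there. So the chosen state has $\sum\ell'_i\le2k+1$.

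The remaining claims can be read off from the plans, using $f^2/q=f\max(f,c)$ and $c,c'=O(1/p)$. ∎

## B Proofs related to the Cuts

### Proof of Lemma 4

Let $y$ be supported on a set of size $s>2k$. Average the RIP inequality over the restrictions of $y$ to $2k$-subsets of that set. Since $B$ has zero diagonal, this gives
$$|y^TBy|\le\delta_{2k}\frac{s-1}{2k-1}\|y\|^2,$$
a bound from [14].

Now include each $i$ in a set $J$ independently with probability $q_i$. Let $y_i=v_i/q_i$ on $J$, and $y_i=0$ elsewhere. The zero diagonal gives $\mathbb E\,y^TBy=v^TBv$. Therefore
$$|v^TBv|\le\delta_{2k}\sum_i\frac{v_i^2}{q_i}\cdot\frac{\mathbb E\max(2k-1,\,|J\setminus\{i\}|)}{2k-1}.$$
The mean and variance of $|J\setminus\{i\}|$ are at most $2k\rho$. So the last fraction is at most $\rho(2k+\sqrt{2k})/(2k-1)\le\rho(1+2/\sqrt k)$. ∎

### Proof of Proposition 3

Put $\omega=(3/4-\delta)/2$, $\delta'=3/4-\omega$ and $\eta=\omega/4800$. Choose $k_0\ge1/\eta$ so that $\delta(1+\eta)(1+2/\sqrt{k_0})\le\delta'$. We take $\varepsilon$ sufficiently small in terms of $\eta$.

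Let $C=\operatorname{Cov}X$, $\sigma_i^2=C_{ii}$, $V=\operatorname{tr}C\le1$ and $\pi_i=\tilde{\mathbb E}Z_i\in[0,1]$. Define
$$p_i=\frac{\mu_i^2}{\mu_i^2+\sigma_i^2},\qquad\text{with }p_i=0\text{ if }\mu_i=0 .$$
Cauchy–Schwarz applied to $\mu_i=\tilde{\mathbb E}X_iZ_i$ gives $p_i\le\pi_i$. Hence $\sum p_i\le k$. Note also that $(1-p_i)\mu_i^2=p_i\sigma_i^2$.

**Step 1: Two simple cuts.** The polynomial $\varepsilon^2-\|Ax-b\|^2$ is a cut. We return it unless
$$\operatorname{tr}(QC)\le\tilde{\mathbb E}\|AX-b\|^2\le2\varepsilon^2. \tag{7}$$

Next let $D$ be diagonal with $\|D\|\le1$. Let $x'$ be the restriction of $\mu$ to the $k$ indices with largest $D_{ii}^2\mu_i^2$. Since $p_i\in[0,1]$ and $\sum p_i\le k$,
$$\|D(\mu-x')\|^2\le\sum_i(1-p_i)D_{ii}^2\mu_i^2=\sum_ip_iD_{ii}^2\sigma_i^2 .$$
By RIP, $\frac74\|D(x-x')\|^2-\|AD(x-x')\|^2$ is a cut. Its coefficients are polynomially bounded, because $\|D(\hat x-x')\|\le2$. We use it for two matrices $D$, and return it if its relaxed expectation is at most $-\eta$. Otherwise
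$$\operatorname{tr}(QDCD)\le\tilde{\mathbb E}\|AD(X-x')\|^2\le\tfrac74\sum_i(1+p_i)D_{ii}^2\sigma_i^2+\eta. \tag{8}$$
For $D=I$ we have $x'=H_k(\mu)$. Then (7) and (8) give $1/8<\sqrt{3.5V+\eta}+\sqrt2\,\varepsilon$. Thus $V\ge1/400$.

**Step 2: The test vectors.** Apply Lemma 5 to the positive $p_i$. Let $R$ be the set of coordinates that have a nonconstant plan, $p_i\ge\eta$ and $\sigma_i^2\ge\eta/k$. Then $|R|\le k/\eta$.

For nonconstant plans outside $R$, replace $f,\tilde f,q,r$ by their means. This preserves the loads and sets $\alpha=0$. By Jensen's inequality, the gain drops by at most $4\alpha^2+7(1+p)\beta^2<9$. These coordinates have $\mu_i^2\le1.5p_i\sigma_i^2$. Their values $p_i\sigma_i^2$ sum to at most $\eta V+(\eta/k)\sum p_i\le2\eta$. After the replacement, therefore,
$$\sum_{i:\,p_i>0}\mu_i^2\Gamma_i\ge-27\eta. \tag{9}$$

Sample $g\sim N(0,C)$, and put $G_i=\operatorname{sign}(\mu_i)g_i/\sigma_i$ for $i\in R$. Evaluate each nonconstant plan at $G_i$. This gives weights $q_i,r_i$ and entries $a_i=\mu_if_i$ and $u_i=\mu_i\tilde f_i$. If $p_i=0$, set all four to zero. Define
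$$F=\tilde{\mathbb E}(X-a)^TB(X-a)-u^TBu,$$
$$N=\tilde{\mathbb E}\|X-a\|^2+\sum_i(1-p_i)\Big(\frac{a_i^2}{q_i}-a_i^2\Big)+\sum_i\frac{u_i^2}{r_i}.$$
Both are functions of $g$, and $N\ge V$. From now on, $\mathbb E$ denotes expectation over $g$.

**Step 3: The expected violation.** Let $\Lambda$ be diagonal, with entries $\lambda_i=\alpha_i|\mu_i|/\sigma_i\in[0,1]$ on $R$ and zero elsewhere. By (1),
$$\mathbb Eu=\mu-\mathbb Ea,\qquad a-\mathbb Ea=u-\mathbb Eu+\Lambda g .$$
Each $u_i$ is a function of $g_i$ that is uncorrelated with $g_i$. Since $\mathbb E[g_j\mid g_i]$ is linear in $g_i$, it is uncorrelated with every $g_j$. Hence $\operatorname{Cov}a=\operatorname{Cov}u+\Lambda C\Lambda$, and
$$\mathbb EF=\operatorname{tr}(BC)+\operatorname{tr}(B\Lambda C\Lambda). \tag{10}$$
This is the cancellation described in Section 3.

Use (8) with $D=\Lambda-\gamma I$. The triangle inequality gives
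$$\sqrt{\operatorname{tr}(Q\Lambda C\Lambda)}\le\sqrt{\operatorname{tr}(QDCD)}+\gamma\sqrt{\operatorname{tr}(QC)} .$$
Combining this with (7) and (10), for small $\varepsilon$ we get
$$4\,\mathbb EF\ge\sum_i\sigma_i^2\big[4+4\lambda_i^2-7(1+p_i)(\lambda_i-\gamma)^2\big]-9\eta .$$
Coordinate $i$ contributes to $\mathbb EN$ the amount
$$\sigma_i^2+\mu_i^2\Big[1-2\theta_i+p_i\,\mathbb Ef_i^2+(1-p_i)\,\mathbb E\frac{f_i^2}{q_i}+\mathbb E\frac{\tilde f_i^2}{r_i}\Big].$$
For $p_i>0$ we have $\sigma_i^2=\mu_i^2(1/p_i-1)$, $\lambda_i\sigma_i=\alpha_i|\mu_i|$ and $\gamma\sigma_i=\beta_i|\mu_i|$. So its contribution to the resulting bound on $\mathbb E[4F-3N]$ is exactly $\mu_i^2\Gamma_i$. For $p_i=0$ the contribution is $\sigma_i^2(1-7\gamma^2)\ge0$. By (9), $\mathbb E[4F-3N]\ge-36\eta$. It follows that
$$\mathbb E[F-\delta'N]\ge\omega V-9\eta\ge3\eta. \tag{11}$$

**Step 4: A good sample.** A coordinate outside $R$ contributes $O(\sigma_i^2)$ to $N$, by the lower bound on its gain. A coordinate in $R$ contributes $O_\eta(\sigma_i^2+g_i^2)$, by Lemma 5. Hence $N=O_\eta(1+\|g\|^2)$.

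We always have $\sum r_i\le2k+1+|R|=O_\eta(k)$. So $B\preceq I$ and Lemma 4 give $F\le O_\eta(N)$. Since $\mathbb E\|g\|^4\le3$, we get $\mathbb E(F-\delta'N)_+^2=O_\eta(1)$. By (11) and Cauchy–Schwarz, $F-\delta'N\ge2\eta$ with probability at least some $c_\eta>0$, which does not depend on $\varepsilon$.

Gebelein's inequality says that functions of two jointly Gaussian variables are no more correlated, in absolute value, than the variables themselves. Thus both $\sum(1-\pi_i)q_i$ and $\sum r_i$ have variance at most
$$\sum_{i,j\in R}\frac{|C_{ij}|}{\sigma_i\sigma_j}\le\frac k\eta\,|R|\,\|C\|_F\le\frac{\varepsilon k^2}{\eta^2}.$$
Their means are at most $k$ and $2k+1$. Apply Chebyshev's inequality to them, and Markov's inequality to $\|g\|^2$. For small $\varepsilon$, with probability at least $c_\eta/2$,
$$F-\delta'N\ge2\eta,\quad\sum_i(1-\pi_i)q_i\le(1+\eta)k,\quad\sum_ir_i\le2(1+\eta)k,\quad\|g\|^2\le4/c_\eta. \tag{12}$$
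The procedure checks (12), and reports failure if it does not hold.

**Step 5: The cut.** Put $\Xi=(1+\|a-\hat x\|)^2/\eta^2$, which is $O_\eta(1)$ under (12). Return
$$P(x,z)=\delta'\Big[\|x-a\|^2+\sum_i(1-z_i)\Big(\frac{a_i^2}{q_i}-a_i^2\Big)\Big]-(x-a)^TB(x-a)+\Xi\Big(\frac{q^T(z-\pi)}k\Big)^2 .$$

We first check that $P(x^\star,z^\star)\ge0$. If $|q^T(z^\star-\pi)|>\eta k$, then the last term is at least $\|x^\star-a\|^2$. This suffices because $B\preceq I$. Otherwise the weights $z_i^\star+(1-z_i^\star)q_i$ sum to at most $2k(1+\eta)$, and Lemma 4 applied to $x^\star-a$ gives the claim.

Next we check that $P$ is violated. By (12) and Lemma 4, $-u^TBu\le\delta'\sum u_i^2/r_i$. Also $\pi_i\ge p_i$, $\|q\|^2\le\sum q_i\le3k$ and $\|\operatorname{Cov}Z\|\le\varepsilon k$. Hence
$$\tilde{\mathbb E}P\le\delta'N-F+3\Xi\varepsilon\le-\eta\le-\varepsilon^2 .$$

Finally, $q_i<1$ only when $p_i\le1/2$. So $a_i^2/q_i-a_i^2\le2N=O_\eta(1)$. Together with $\|B\|\le n$, this bounds the coefficients of $P$. ∎

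## C Proofs related to ICP

If $k<k_0$, exhaustive search over supports takes polynomial time. Assume from now on that $k\ge k_0$.

**Lemma 10.** *If $\|b-A\hat x\|=1/4$ and $\|e\|\le\varepsilon$, then with high probability a stage of ICP reports a vector in polynomial time.*

*Proof.* Let $y^\star=(x^\star-\hat x,\,z^\star/\sqrt k)$, so that $\|y^\star\|^2\le2$. Consider a call Search$(y_0)$ with $\|y_0\|^2\le2$. Put $d=y^\star-y_0$ and $\xi^\star=(d,dd^T)$. Then $\|d\|^2\le8$.

Every projection in the call is onto a convex set containing $\xi^\star$. So $\|\xi-\xi^\star\|$ never increases from its initial value $\|\xi^\star\|=O(1)$. By Proposition 3, each cut reduces its square by at least $1/\operatorname{poly}(n)$. We find each cut with high probability by repeated sampling. After polynomially many rounds, the call therefore reports a vector or returns at step 3.

Suppose it returns at step 3. Let $\Sigma=\tilde{\mathbb E}(Y-y_0)(Y-y_0)^T$ and $s=d^T\Sigma d$. Then $\Sigma\succeq\operatorname{Cov}Y$ and $\operatorname{tr}\Sigma\le8$. From $\|\xi-\xi^\star\|\le\|\xi^\star\|$ we get
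$$\varepsilon^2<\|\xi\|^2\le2\langle\xi,\xi^\star\rangle\le2\sqrt s+2s ,$$
so $s\ge\varepsilon^4/16$.

Let $L$ be the span of the eigenvectors of $\Sigma$ with eigenvalue at least $\varepsilon^4/256$. Its dimension is $O(\varepsilon^{-4})$. If $d_L$ is the projection of $d$ onto $L$, then $s\le8\|d_L\|^2+\varepsilon^4/32$. Thus $\|d_L\|^2\ge\varepsilon^4/256$.

Take an $(\varepsilon^2/32)$-net of the ball of radius $3$ in $L$. The new centers are the points $y_0+w$, for $w$ in the net, projected onto the ball of radius $\sqrt2$. There are $O_\varepsilon(1)$ of them. One has squared distance at most $\|d\|^2-3\varepsilon^4/1024$ from $y^\star$.

Such a decrease can occur only $O(\varepsilon^{-4})$ times in succession. So some call within that depth reports a vector. The recursion tree has constant size. ∎

### Proof of Theorems 1 and 2

Return to the original scale. By Lemma 10, a stage halves the residual whenever $\|e\|\le4\varepsilon\|b-A\hat x\|$. A stage never increases the residual. After at most $t$ stages,
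$$\|b-A\hat x\|\le\max\{2^{-t}\|b\|,\ \|e\|/(4\varepsilon)\}.$$
RIP gives $\|\hat x-x^\star\|\le2\|b-A\hat x\|+2\|e\|$. This proves Theorem 2.

Now suppose $e=0$ and the input is rational, of size $\mathcal L$. By Cramer's rule, every nonzero entry of $x^\star$ has magnitude at least $2^{-\operatorname{poly}(\mathcal L)}$. After polynomially many stages the error is smaller than this, so $\operatorname{supp}x^\star\subseteq\operatorname{supp}\hat x$. Least squares on $\operatorname{supp}\hat x$ then returns $x^\star$. This proves Theorem 1. ∎

## D Evidence for the Hardness Assumption

Let $v$ have a uniformly random support and nonzero entries of magnitude $1/\sqrt k$, with either positive or random signs. Take $\log n\le k\le n^{1/4}$ and $m=\lfloor k^{3/2}\log n\rfloor$.

For degree $D\le m$, the formula of [3], also used in [10], bounds the squared norm of the degree-$D$ likelihood ratio by
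$$\mathbb E\sum_{j\le D/2}\frac{(m\langle v,v'\rangle^2)^j}{j!},$$
where $v'$ is an independent copy of $v$.

The two supports meet in $s\ge1$ points with probability at most $(k^2/n)^s\le n^{-s/2}$. In that event $|\langle v,v'\rangle|\le s/k$.

- If $s\le\sqrt k/4$, the sum is at most $\exp(ms^2/k^2)\le n^{s/4}$.
- If $s>\sqrt k/4$, the sum is at most $3m^{D/2}$. This is at most $3n^{s/4}$ provided $D\le\sqrt k\log n/(8\log m)$.

The norm is therefore $1+o(1)$ up to a degree growing faster than $\log n$. This is the usual low-degree evidence against polynomial-time detection. It supports the assumption but does not prove it, and Theorems 1 and 2 do not depend on it.
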